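# NEGATIVE CURVES ON COBLE SURFACES

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a Coble surface, that is, a smooth projective rational surface on which $-2K_X$ is effective and $-K_X$ is not. The oldest example is the plane blown up at the ten nodes of a rational sextic. For a general sextic, Coble [Co] identified the automorphism group with the congruence subgroup of level 2 in the Weyl group of $E_{10}$ (see also [CaD]). In particular, the negative curves, by which we mean irreducible curves of negative self-intersection, form finitely many orbits.

Dolgachev and Zhang [DZ] divided all Coble surfaces into those of elliptic type and those of rational type, and asked how much of this finiteness survives. Their Theorem 6.7 proves it for complex surfaces which are of elliptic type, terminal, of K3-type and general. For surfaces of rational type they conjectured that the set of negative curves is itself finite [DZ, 6.11].

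Totaro's theorem on complex klt Calabi–Yau pairs [To] gives finiteness modulo automorphisms whenever $|-2K_X|$ has a reduced member $D$. If $D$ is not reduced, the pair $(X,\frac12D)$ is not klt, and need not be log canonical. Finiteness was claimed to fail in this case [DZ, Example 6.10], and the example is quoted in [To, §1] as a failure of the cone conjecture for log canonical surfaces. Benzerga [Be, Example 3.2] reports that Dolgachev pointed out a gap in its proof. For the closely related Enriques surfaces, the cone conjecture was recently proved in all characteristics by Brandhorst, Martin and Schnieders [BMS], using bielliptic involutions.

We prove three results. First, automorphisms of level 2 exist on every Coble surface. An isometry of $\operatorname{Pic}X$ which is trivial modulo 2, fixes the classes of an explicit finite set of curves, and takes some ample class to an ample class, is induced by an automorphism (Theorem 1.5).

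Second, **every Coble surface, in every characteristic, has finitely many negative curves modulo automorphisms**. Moreover, its automorphism group has a rational polyhedral fundamental domain on the effective nef cone (Theorem 4.3). Thus all the hypotheses of [DZ, Theorem 6.7] can be removed, and the conclusion of [DZ, Example 6.10] is false.

Third, we settle the conjecture on surfaces of rational type. **It is true for minimal Coble surfaces** (Theorem 5.3), **and false in general** (Theorem 6.1). The counterexample has Picard number 18 and exists in every characteristic.

The first result is proved on a double cover of $X$, which may be a K3, rational or irrational ruled surface. Extending an isometry of level 2 to a double cover is an idea familiar from Enriques surfaces [BP].

The ground field $k$ is algebraically closed, with no restriction on its characteristic or cardinality.

## 1. Preliminaries and the double cover

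**1.1** Throughout, $X$ is a Coble surface, $K=K_X$, and $D\in|-2K|$ is fixed. Since $\operatorname{Pic}X$ has no torsion, $D$ is not twice a divisor. We have $K^2<0$, and $D_{\rm red}$ has simple normal crossings [DZ, 1.1, 1.4]. We write $\operatorname{Aut}(X)^*$ for the image of $\operatorname{Aut}(X)$ in $O(\operatorname{Pic}X)$.

We use the following standard facts about a smooth rational surface.

- An effective divisor $\Theta$ has $h^1(\mathcal O_\Theta)=h^0(K+\Theta)$. If this number vanishes, a line bundle on $\Theta$ is determined by its degrees on the components [Ar, Theorem 1.7].
- A nef class $f$ with $f^2=0$ and $K\cdot f=-2$ is the fibre class of a $\mathbb P^1$-fibration. We call it a *ruling*.
- For an irreducible curve $R$, Riemann–Roch and adjunction give
$$\chi(R):=\chi(\mathcal O(R))=p_a(R)-K\cdot R.\tag{1.1}$$

**1.2 Lemma.** *Let $\mathcal P\subset\operatorname{Pic}X$ be the set of effective classes $x$ with $\chi(x)>0$.*

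1. *If $N$ is nef and $K\cdot N<0$, then $\mathcal P=\{x:\chi(x)>0,\ x\cdot N\ge0\}$. Every nef class lies in $\mathcal P$.*
2. *An irreducible curve $R\not\subset D$ either has class in $\mathcal P$ or is a $(-2)$-curve disjoint from $D$. If it is negative, it is a $(-1)$-curve or a $(-2)$-curve.*

*Proof.* If $\chi(x)>0$, then $x$ or $K-x$ is effective, and in the second case $x\cdot N<0$. A nef class $x$ has $K\cdot x\le0$, hence $\chi(x)>0$. Part (2) follows from $K\cdot R\le0$, (1.1) and adjunction. ∎

**1.3 Lemma.** *Every nef divisor $L$ on $X$ is semiample.*

*Proof.* Suppose that $L^2>0$. The curves orthogonal to $L$ form a negative definite configuration. Let $\Theta\ge0$ be supported on it. If $R\in|K+\Theta|$, then $2\Theta\sim2R+D$. As $2\Theta$ does not move, this is an equality of divisors, which is impossible. Hence $h^1(\mathcal O_\Theta)=0$. By [Ar, §2], the configuration contracts to rational singularities of a projective surface, and $L$ descends to that surface. It is ample there by Nakai's criterion.

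Suppose that $L^2=0$ and $L\not\sim0$. By the Hodge index theorem it suffices to show that $h^0(2L)\ge2$. If $K\cdot L<0$, this follows from Riemann–Roch. If $K\cdot L=0$, Riemann–Roch gives $R_1\in|L|$ and $R_2\in|K+L|$. Then $2R_1$ and $2R_2+D$ are distinct members of $|2L|$. ∎

**1.4** Write $D=2A+B$ with $B\ne0$ reduced. The relation $B\sim-2(K+A)$ defines an integral double cover
$$W_0=\operatorname{Spec}\bigl(\mathcal O_X\oplus\mathcal O_X(K+A)\bigr),$$
given locally by $z^2=b$, where $b$ is an equation of $B$. Let $\pi:W\to X$ be its normalization, $\nu:S\to W$ the minimal resolution, and $\varphi=\pi\nu$.

The map $\pi$ is flat, so there is an exact sequence
$$0\to\mathcal O_X\to\pi_*\mathcal O_W\to\mathcal O_X(K+Z)\to0\tag{1.2}$$
with a divisor $Z\ge A$. If $\operatorname{char}k\neq2$, then $W=W_0$ and $Z=A$. In characteristic 2, the divisor $Z-A$ records the non-normality of $W_0$.

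The surface $W$ is Gorenstein, with $\omega_W=\pi^*\mathcal O_X(-Z)$ [CD, §0.1]. Therefore
$$C:=\varphi^*Z+\Theta\in|-K_S|,$$
where $\Theta\ge0$ is $\nu$-exceptional. Let $\ell$ be the length of $R^1\nu_*\mathcal O_S$. Then $\Theta=0$ if and only if $\ell=0$.

Since $h^0(\mathcal O_W)=1$ and $h^1(\mathcal O_X)=0$, the sequence (1.2) gives
$$h^1(\mathcal O_Z)=h^0(K+Z)=0,\qquad\chi(\mathcal O_S)=2-h^0(\mathcal O_Z)-\ell.\tag{1.3}$$
If $C\ne0$, the surface $S$ is birationally ruled. So there are three cases.

- **Case I:** $Z=0$ and $\ell=0$. Then $S$ is a K3 surface and $D=B$.
- **Case II:** $h^0(\mathcal O_Z)+\ell=1$. Then $S$ is rational, and either $C=\varphi^*Z$, or $Z=0$ and $\varphi(C)$ is a point.
- **Case III:** $S$ is irrational ruled. This does not occur in characteristic 2, where $k(S)\subset k(X)^{1/2}$ and $S$ is unirational.

**1.5 Theorem.** *Let $\gamma$ be an isometry of $\operatorname{Pic}X$ which acts trivially on $\operatorname{Pic}X/2\operatorname{Pic}X$, fixes the class of every component of $D+Z$, and takes some ample class to an ample class. Then $\gamma$ is induced by an automorphism of $X$.*

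The proof occupies the rest of this section and the next two.

**1.6** Write $\gamma=1+2\delta$, and define
$$\beta(y)=y+\varphi^*\delta\varphi_*y,\qquad y\in\operatorname{Pic}S.\tag{1.4}$$
Then $\beta\varphi^*=\varphi^*\gamma$, and $\beta$ is the identity on $\ker\varphi_*=(\varphi^*\operatorname{Pic}X)^\perp$. Hence $\beta$ is an isometry. It fixes the classes of the $\nu$-exceptional curves and of the components of $C$.

Let $H$ and $\gamma H$ be ample, and let $\Xi$ be a $\nu$-ample exceptional divisor. For $m\gg0$, the isometry $\beta$ takes the ample class $m\varphi^*H+\Xi$ to the ample class $m\varphi^*\gamma H+\Xi$.

**1.7 Lemma.** *In Case I or II, suppose that $\beta=g^*$ for an automorphism $g$ of $S$ which is the identity on the scheme $C$. Then $g$ descends to an automorphism of $X$ inducing $\gamma$.*

*Proof.* Choose a birational morphism $X\to\mathbf F_n$. Let $L'$ be the pull-back of the very ample class $s_0+(n+1)f$, where $s_0^2=-n$ and $f$ is the ruling. Then $h^0(L')=\chi(L')$ and $h^0(K+L')=0$. Put $L=\gamma^{-1}L'$, and fix an isomorphism $\theta:g^*\varphi^*L\to\varphi^*L'$.

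Let $t\in H^0(X,L)$, and consider
$$t'=\theta(g^*\varphi^*t)\in H^0(X,L'\otimes\pi_*\mathcal O_W).$$
We claim that its image $t''$ in $H^0(L'+K+Z)$ vanishes. This is clear if $Z=0$.

Otherwise $C=\varphi^*Z$, and $L|_Z\cong L'|_Z$ by (1.3). Since $h^0(\mathcal O_C)=1$, the isomorphism $\theta|_C$ is the pull-back of an isomorphism on $Z$. Thus $t'|_C$ is the pull-back of a section on $Z$. As $(\pi_*\mathcal O_W)|_Z$ injects into $\varphi_*\mathcal O_C$, we get $t''|_Z=0$. So $t''$ comes from $H^0(L'+K)=0$, which proves the claim.

Therefore $g^*$ maps $H^0(X,L)$ into $H^0(X,L')$. The class $L$ is nef because $\varphi^*L$ is, so $h^0(L)\ge\chi(L)=h^0(L')$ and the map is onto. It follows that $g^*k(X)\supset k(X)$. Both fields have index 2 in $k(S)$, so they coincide.

The automorphism $g$ descends to $W$, since it preserves the $\nu$-exceptional curves. As $\pi$ is finite and $X$ is normal, it descends further to $X$. The induced action is $\gamma$ because $\varphi^*$ is injective. ∎

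## 2. The rational cover

We need a Torelli theorem for anticanonical surfaces. For integral curves and for cycles, such results go back to Looijenga and Harbourne ([Lo], [Ha]; see also [GHK]). Moduli of surfaces with arbitrary anticanonical curves are studied by Rains [Ra]. We claim no priority for the following version, but include a proof valid for non-reduced curves in all characteristics.

**2.1 Proposition.** *Let $S\ne\mathbb P^2$ be a smooth projective rational surface, and let $C\in|-K_S|$. Let $\beta$ be an isometry of $\operatorname{Pic}S$ which fixes the classes of the components of $C$, takes some ample class to an ample class, and satisfies $\beta(y)|_C\cong y|_C$ for all $y$. Then $\beta=g^*$ for an automorphism $g$ which is the identity on the scheme $C$.*

*Proof. Step 1: $\beta$ preserves effective classes.* Let $R\not\subset C$ be an irreducible curve, and put $y=\beta R$. The class $y$ has positive degree with respect to an ample class, so $h^2(y)=h^0(-y)=0$. By (1.1), $y$ is effective unless possibly $R$ is a $(-2)$-curve disjoint from $C$. In that case $\chi(y)=0$ and $y|_C$ is trivial. The exact sequence
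$$H^1(y)\to H^1(\mathcal O_C)=k\to H^2(K_S+y)=0$$
then gives $h^0(y)=h^1(y)\ge1$. The same argument applies to $\beta^{-1}$.

Thus $\beta$ is an automorphism of the monoid of effective classes. The class of a $(-1)$-curve is indecomposable in this monoid, so $\beta$ takes it to the class of a $(-1)$-curve. The induced isometry between the two blown-down surfaces again preserves canonical and effective classes. Consequently $\beta$ carries a sequence of blow-downs
$$S=S_m\to\dots\to S_0=\mathbf F_n$$
to another sequence $S=S'_m\to\dots\to S'_0$. We mark images under $\beta$ by primes.

We shall identify $S_i$ with $S'_i$ inductively, compatibly with $\beta$ and with the two maps from $C$. For $i=m$ this gives $g$.

*Step 2: the ruled surfaces.* Let $f$ be the pull-back of the ruling of $S_0$. The classes $K_S+f$ and $K_S+f'$ have no cohomology, so
$$H^0(S,f)=H^0(C,f|_C)\cong H^0(S,f').$$
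We obtain fibrations $\rho,\rho':S\to\mathbb P^1$ which agree on $C$.

Let $L$ be the pull-back of a class of relative degree one on $S_0$. Then $R\rho_*(K_S+L)=0$, and likewise with primes. Hence
$$\rho_*L=\rho_*(L|_C)\cong\rho'_*L'.$$
This identifies $S_0=\mathbb P(\rho_*L)$ with $S'_0$. Both maps from $C$ are given by the evaluation map $\rho^*\rho_*(L|_C)\to L|_C$, so they agree.

*Step 3: a blow-up.* Suppose that $S_{i-1}=S'_{i-1}=T$, and that the two morphisms $\sigma,\sigma':S\to T$ restrict to the same map $j:C\to T$. Let $x,x'\in T$ be the next centres, and let $e,e'$ be the total transforms on $S$ of their exceptional curves.

The class $K_S+e$ has no cohomology, so $H^0(C,e|_C)$ is spanned by the canonical section. The same holds for $e'$. We can therefore identify $\mathcal O_C(-e)$ and $\mathcal O_C(-e')$ with one sheaf $\mathcal L$ so that their canonical maps to $\mathcal O_C$ become one map $u$.

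We have
$$R\sigma_*\mathcal O(K_S-e)=R\sigma_*\mathcal O(K_S)=\mathcal O(K_T),\qquad R\sigma_*\mathcal O(-e)=\mathfrak m_x.$$
Pushing forward the restriction sequences for $C$, we see that $j_*u$ is the inclusion
$$\mathfrak m_x/\mathcal O(K_T)\hookrightarrow\mathcal O_T/\mathcal O(K_T).$$
Its cokernel is $k(x)$, and for the same reason it is $k(x')$. So $x=x'$ and $S_i=S'_i$.

The two maps $\mathfrak m_x\to j_*\mathcal L$ defined by $\sigma$ and $\sigma'$ have the same composite with the injection $j_*u$, so they coincide. They determine the two maps $C\to S_i=\mathbb P(\mathfrak m_x)$, which therefore coincide too. ∎

**2.2** *Proof of Theorem 1.5 in Case II.* Since $\gamma$ fixes the components of $Z$, every class $\delta x$ has degree zero on them. By (1.3) it is trivial on $Z$. So $\varphi^*\delta x$ is trivial on $C$ if $C=\varphi^*Z$. The same is obviously true if $\varphi(C)$ is a point. By (1.4) and 1.6, the isometry $\beta$ satisfies the hypotheses of Proposition 2.1. Now apply Lemma 1.7. ∎

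## 3. The K3 and irrational covers

**3.1** *Case I in characteristic zero.* By the Lefschetz principle we may take $k=\mathbb C$. Formula (1.4) defines a Hodge isometry of $H^2(S,\mathbb Z)$ which takes an ample class to an ample class. By the Torelli theorem for K3 surfaces, it is induced by an automorphism. Lemma 1.7 then gives the required automorphism of $X$. This automorphism lifts to $W$, so it preserves the branch curve $B$.

In positive characteristic we lift the pair $(X,B)$ and specialize, in the spirit of [LM]. We use the theorem that a K3 surface has no non-zero regular vector field [RS].

**3.2 Lemma.** *In Case I, $H^2(X,T_X(-\log B))=0$.*

*Proof.* We have $\det\Omega_X(\log B)=K+B$ and $2K+B\sim0$. By Serre duality, the group in question is dual to $H^0(T_X(-\log B))$. Let $v$ be an element of the latter.

Suppose that $\operatorname{char}k\ne2$. Then $v$ lifts to $W$ by the formula $v(z)=\frac12(v(b)/b)z$. The singular points of $W$ are the points $z^2=xy$ over the nodes of $B$. The lift preserves their maximal ideals, so it lifts further to $S$. Hence $v=0$.

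Suppose that $\operatorname{char}k=2$. The forms $db/b$ glue to a section $\eta$ of $\Omega_X(\log B)$, which has no zeros on $B$. Its zeros are the images of the singular points of $W=W_0$ not lying over $B$, so they are finite in number. The contraction $\langle v,\eta\rangle$ is a constant.

If this constant were non-zero, $\eta$ would have no zeros, and $W$ would again have only the singular points $z^2=xy$. The global vector field $z\,\partial/\partial z$ would then lift to $S$, which is impossible. So $v$ is a section of $\ker\eta\cong\mathcal O(-K-B)\cong\mathcal O(K)$, and $v=0$. ∎

**3.3** *Case I in positive characteristic.* By Lemma 3.2, the pair $(X,B)$ lifts formally over the ring $\Lambda$ of Witt vectors. Line bundles lift uniquely, because $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. So the lift algebraizes to a smooth projective scheme $\mathcal X/\Lambda$ with a relative simple normal crossing divisor $\mathcal B\sim-2K_{\mathcal X/\Lambda}$.

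By semicontinuity and Castelnuovo's criterion, the geometric generic fibre is a Coble surface. Its Picard lattice contains the unimodular lattice $\operatorname{Pic}X$ and has the same rank $10-K^2$, so the two coincide. By 3.1, $\gamma$ is induced by an automorphism $g$ of the geometric generic fibre preserving $\mathcal B$. After a finite extension of $\Lambda$, we regard $g$ as a birational self-map of $\mathcal X$. We now adapt the argument of [MM].

Let $\omega$ be a rational section of $2K_{\mathcal X/\Lambda}$ with divisor $-\mathcal B$. Then $g^*\omega=c\,\omega$ with $c$ in the fraction field of $\Lambda$. Let $t$ be a uniformizer of $\Lambda$, and let $\xi$ be the generic point of the closed fibre. The map $g$ is defined at $\xi$. Near $g(\xi)$, choose étale coordinates $x,y$ over $\Lambda$ such that
$$\omega=(\text{unit})\,\frac{(dx\wedge dy)^2}{x^ay^b},\qquad a,b\in\{0,1\}.$$
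Write $g^*x=t^mx_1$ and $g^*y=t^ny_1$, where $m,n\ge0$ and $x_1,y_1$ are units at $\xi$. Then
$$\operatorname{ord}c=(2-a)m+(2-b)n+2\operatorname{ord}_\xi(dx_1\wedge dy_1)\ge0.$$
The same computation for $g^{-1}$ gives $\operatorname{ord}c\le0$. So all three terms vanish, and $g$ and $g^{-1}$ are étale at $\xi$.

Thus $g$ is an isomorphism in codimension one. It takes a relatively ample class to a relatively ample class, so it is an automorphism of $\mathcal X$. Its restriction to $X$ induces $\gamma$. ∎

**3.4** *Case III.* We show that $\gamma=1$. Here $\operatorname{char}k\ne2$ and $W$ has only nodes, so the Albanese fibration of $S$ factors through $W$. The covering involution acts non-trivially on its base, since $X$ is rational. Passing to the quotient, we get a ruling $f$ on $X$ with $f\cdot B=0$. A smooth rational curve disjoint from $B$ lifts to $W$, and hence lies in a fibre of $f$.

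Let $\mathcal W$ be the group generated by the reflections in the $(-2)$-curves disjoint from $D$. It fixes $f$, $K$ and the components of $D$. By Lemma 1.2(1), both $\mathcal W$ and $\gamma$ preserve $\mathcal P$.

Choose $f'$ in the orbit $\mathcal W\gamma f\subset\mathcal P$ of least degree with respect to an ample class. By minimality, $f'$ is non-negative on the $(-2)$-curves disjoint from $D$. Like $f$, it is also non-negative on $\mathcal P$ and on the components of $D$. By Lemma 1.2(2) it is nef, so it is a ruling with $f'\cdot B=0$. Its general member must then be a fibre of $f$. Hence $f'=f$ and $\gamma f=f$.

Contract the singular fibres of $f$ to obtain a surface $\mathbf F_n$, with exceptional classes $e_i$. Then $f^\perp=\langle f,e_1,e_2,\dots\rangle$. The class $\gamma e_i\in f^\perp$ has square $-1$ and is congruent to $e_i$ modulo 2, so it equals $\pm e_i+2cf$ for an integer $c$. Intersecting with $K$ gives $\gamma e_i=e_i$. Since $K$, $f$ and the $e_i$ span $\operatorname{Pic}X\otimes\mathbb Q$, we get $\gamma=1$. This completes the proof of Theorem 1.5. ∎

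## 4. Finiteness modulo automorphisms

A *blow-down structure* $\mu$ is a sequence of contractions of $(-1)$-curves
$$X=X_m\to\dots\to X_0=\mathbf F_n,$$
together with a ruling of $X_0$. It is determined by the associated basis $s_0,f,e_1,\dots,e_m$ of $\operatorname{Pic}X$. We identify classes on $X_i$ with their pull-backs, and write $K_i=K_{X_i}$.

**4.1 Proposition.** *The blow-down structures of $X$ form finitely many $\operatorname{Aut}(X)$-orbits.*

*Proof.* The integer $n$ is bounded, by Lemma 1.2(2). Put $H_0=s_0+(n+1)f$ and $H_i=2H_{i-1}-e_i$. Then $H=H_m$ is very ample, and its coordinates depend only on $n$. So $H^2$ and $H\cdot D=-2K\cdot H$ are bounded independently of $\mu$.

A member of $|\varphi^*H|$ is nef and big, hence numerically 1-connected, hence of non-negative arithmetic genus. This gives
$$-2\le\varphi^*H\cdot(\varphi^*H+K_S)=2H^2-2H\cdot Z.$$
So $H\cdot Z$ is bounded too. Each component of $D+Z$ thus has fixed square and bounded $H$-degree. By the Hodge index theorem, its coordinates in the basis of $\mu$ take finitely many values.

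Attach to $\mu$ the integer $n$, these coordinates, and the image of its basis in $\operatorname{Pic}X/2\operatorname{Pic}X$. There are finitely many possible data. If two structures have the same data, the isometry taking one basis to the other satisfies the hypotheses of Theorem 1.5. ∎

**4.2** Let $L$ be a non-negative real combination of integral nef classes. We construct a blow-down structure adapted to $L$.

Suppose that $X_i$ has been constructed, with $i\ge1$, and let $L_i$ be the direct image of $L$ on it. Let $t_i$ be the minimum of $L_i\cdot E$ over the $(-1)$-curves $E$ of $X_i$. The minimum is attained, because these numbers lie in a finitely generated submonoid of $\mathbb R_{\ge0}$. Contract a curve attaining it to obtain $X_{i-1}$.

All $K_i$-negative extremal rays of $X_i$ are spanned by $(-1)$-curves. So Mori's cone theorem shows that
$$L_i+t_iK_i=L_{i-1}+t_iK_{i-1}$$
is nef. Hence $t_1\ge\dots\ge t_m\ge t_{m+1}:=0$, and
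$$L=(L_0+t_1K_0)+\sum_{i=1}^m(t_i-t_{i+1})(-K_i),\tag{4.1}$$
where the first summand is nef on $X_0$.

**4.3 Theorem.** *Let $X$ be any Coble surface.*

1. *The group $\operatorname{Aut}(X)^*$ has a rational polyhedral fundamental domain on the cone $\operatorname{Nef}^e(X)$ of nef effective real classes.*
2. *There are finitely many $\operatorname{Aut}(X)$-orbits of negative curves, and of morphisms $h$ from $X$ onto normal projective varieties with $h_*\mathcal O_X=\mathcal O$.*
3. *The group $\operatorname{Aut}(X)^*$ has finite index in the group of all isometries preserving $K$ and the set of effective classes.*

*Proof.* Consider a cone spanned by finitely many effective $\mathbb Q$-divisors. Its intersection with the nef cone is rational polyhedral, because only the components of these divisors have to be tested. In particular, every class in $\operatorname{Nef}^e(X)$ is a non-negative combination of integral nef classes.

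For a blow-down structure $\mu$, let $\Pi_\mu$ be the intersection of the nef cone with the cone spanned by $f$, $s_0+nf$ and $-K_1,\dots,-K_m$. Each $-2K_i$ is effective, so $\Pi_\mu$ is a rational polyhedral subcone of $\operatorname{Nef}^e(X)$. By (4.1), these cones cover $\operatorname{Nef}^e(X)$. By Proposition 4.1, they form finitely many orbits.

By [To, Lemma 2.2], if $\operatorname{Nef}^e(X)$ is a union of finitely many orbits of rational polyhedral cones, then it has a rational polyhedral fundamental domain. That lemma is a statement of hyperbolic geometry, independent of the ground field. This proves (1).

Classes in the relative interior of one face of $\Pi_\mu$ vanish on the same curves. So the sets $\{R:L\cdot R=0\}$, for integral nef $L$, form finitely many orbits. Each morphism in (2) is determined by such a set. A single negative curve $R$ is such a set too: take $L=(H\cdot R)R-(R^2)H$ with $H$ ample. This proves (2).

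The group in (3) acts on the blow-down structures as in Step 1 of 2.1, and the action is free. So (3) follows from Proposition 4.1. ∎

**4.4 Corollary.** *The following are equivalent for a Coble surface: it has finitely many negative curves; $\operatorname{Aut}(X)^*$ is finite; its nef cone is spanned by finitely many semiample classes.*

*Proof.* The negative curves span $\operatorname{Pic}X\otimes\mathbb Q$, so the first condition implies the second. The second implies the third by Theorem 4.3(1) and Lemma 1.3. The third implies the first, since negative curves span distinct extremal rays of the cone of curves. ∎

**4.5 Remark.** Theorem 4.3 contradicts [DZ, Example 6.10], and the error can be located directly. The surface there is a blow-up of each of two Halphen surfaces $V,V'$, at a point of the double component of a fibre of type $I_0^*$. It is asserted that a subgroup of finite index in $\operatorname{Aut}(X)$ descends to $V$. However, a subgroup of finite index of the translations of $V'$ fixes four points of the double component, and so fixes that component pointwise. These translations lift to $X$, and the exceptional curve of $X\to V$ has an infinite orbit under them.

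## 5. Minimal surfaces of rational type

**5.1** We recall the terminology of [DZ, 1.1, 2.1, 2.9]. A Coble surface is *minimal* if no proper blow-down of it is a Coble surface.

Let $X_1$ be a Coble surface, and let $E$ be a $(-1)$-curve whose contraction $Y$ has $|-K_Y|\ne\emptyset$. Let $|M|$ be the mobile part of $|-2K_{X_1}+2E|$. It is non-zero, since this system contains both a member which is twice a divisor and a member which is not.

The surface $X_1$ is of *elliptic type with respect to $E$* if $|K_{X_1}+M|\ne\emptyset$. This is the condition $p_a(M)=1$ of [DZ]. A Coble surface $X$ is of *rational type* if it has no birational morphism, the identity included, onto a surface $X_1$ of elliptic type with respect to some curve.

**5.2 Lemma.** *Let $M\not\sim0$ be a nef divisor on $X$ with $|K+M|=\emptyset$. Then $|M-f|\ne\emptyset$ for some ruling $f$ of $X$.*

*Proof.* Apply 4.2 to $M$. The numbers $t_i$ are integers. Suppose that $i$ is the largest index with $t_i>0$. Then $M=M_i$, and $M+K_i$ is nef, hence effective by Lemma 1.2. So $K+M$ is effective, a contradiction. Thus all $t_i$ vanish, and $M$ is a non-zero nef class on $\mathbf F_n$. For such a class the assertion is clear. ∎

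**5.3 Theorem.** *A minimal Coble surface of rational type has finitely many negative curves. Moreover, either $-K$ is big, or the components of $D$ span a negative definite sublattice of corank one.*

*Proof.* By minimality and Lemma 5.2, for every $(-1)$-curve $E$ there is a ruling $f$ with
$$|D+2E-f|\ne\emptyset.\tag{5.1}$$
Let $P$ be the positive part of the Zariski decomposition of $D$.

If $P^2>0$, then $-K$ is the sum of an ample $\mathbb Q$-divisor $H$ and an effective one. All but finitely many negative curves $R$ then satisfy $H\cdot R\le-K\cdot R\le1$. So there are finitely many negative curves.

Suppose that $P\ne0$ and $P^2=0$. By Lemma 1.3, $P$ defines a fibration, and its fibre $F$ satisfies $F\cdot D=0$. Since $K\cdot D=-2K^2>0$, some fibre has a component of positive $K$-degree. As $K\cdot F=0$, this fibre also contains a $(-1)$-curve $E$. Then (5.1) gives $F\cdot f=0$, so $F$ is proportional to $f$. This contradicts $K\cdot f=-2$.

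There remains the case $P=0$, in which $D$ is negative definite. Let $\bar x$ denote the orthogonal projection of a class $x$ to the complement $D^\perp_{\mathbb Q}$ of the components of $D$. If $x$ is non-negative on these components, then $\bar x-x$ is a non-negative combination of them.

Let $E$ and $f$ be as in (5.1). Then $\bar f$ is nef, and $\bar f^2>0$ because $f\cdot D\neq0$. The divisor $f+\epsilon D$ is big for small $\epsilon>0$, so $D+E$ supports a big divisor. Hence $E\not\subset D$, $\bar E^2>0$, and $\bar E$ is nef. Intersecting (5.1) with $\bar f$ and with $\bar E$, we get
$$\bar f^2\le2\bar f\cdot\bar E\le4\bar E^2.$$

The numbers $\bar E^2$ have bounded denominators, so we may choose $E$ with $\bar E^2$ least. For every $(-1)$-curve $E'$, the Hodge index theorem now gives
$$\bar f\cdot E'\ge\sqrt{\bar f^2\,\bar E'^2}\ge\tfrac12\bar f^2.\tag{5.2}$$

Let $F$ be a singular fibre of $f$. Its $(-1)$-curves have total multiplicity at least 2, because $K\cdot F=-2$. On the other hand, $\bar f\cdot F=\bar f^2$. So (5.2) is an equality for each of these curves $E'$, and $\bar E'$ is proportional to $\bar f$.

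Any other component $R$ of $F$ outside $D$ is a $(-2)$-curve disjoint from $D$. It satisfies $R\cdot\bar f=R\cdot f=0$, hence $R\cdot E'=R\cdot\bar E'=0$. The union of these components is therefore disjoint from the rest of $F$, so it is empty.

Thus all fibre components project into $\mathbb Q\bar f$. Together with the components of $D$, they span $\operatorname{Pic}X\otimes\mathbb Q$. Hence $D^\perp_{\mathbb Q}$ has dimension one. Automorphisms permute the components of $D$, the only member of $|-2K|$, so $\operatorname{Aut}(X)^*$ is finite. Corollary 4.4 finishes the proof. ∎

## 6. A surface of rational type with infinitely many negative curves

**6.1 Theorem.** *Over every algebraically closed field there is a Coble surface of rational type with $K^2=-8$ and infinitely many $(-1)$-curves.*

The construction was suggested by the plane maps $(u,v)\mapsto(v,\,u+r(v))$, with $r$ a rational function, of the kind studied in [BK]. The proof does not use these maps.

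**6.2** Let $T$ be the smooth toric surface with torus coordinates $x,w$ whose boundary curves correspond to the following rays $(\operatorname{ord}x,\operatorname{ord}w)$:
$$U=(0,1),\quad G_i=(-1,4-i),\quad V=(0,-1),\quad G'_i=(1,-i)\qquad(0\le i\le4).$$
They form the cycle $U,G_0,\dots,G_4,V,G'_4,\dots,G'_0$. The involution $\iota(x,w)=(x^{-1},x^4w)$ preserves $U$ and $V$, and exchanges $G_i$ with $G'_i$. From now on, a prime on a curve or class denotes its image under $\iota$.

Let $H_0$ be the closure of $\{w=1\}$. Blow up successively:

1. the point $H_0\cap G_4$, obtaining $H_1$;
2. the point $H_1\cap G_4$, obtaining $H_2$;
3. a point of $H_2$ not on $H_1+G_4$, obtaining $H_3$;
4. a point of $H_3$ not on $H_2$, obtaining $H_4$.

Make also the four blow-ups corresponding to these under $\iota$. The resulting surface $X$ has $K^2=-8$ and Picard number 18. On it,
$$U^2=V^2=-4,\quad G_4^2=-3,\quad G_i^2=H_i^2=-2\ \ (1\le i\le3),\quad G_0^2=H_0^2=H_4^2=-1.$$
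Besides the intersections in the cycle and in the two chains $H_0,\dots,H_4$ and $H'_0,\dots,H'_4$, the only non-zero ones are
$$G_4\cdot H_2=G'_4\cdot H'_2=H_0\cdot G'_0=H'_0\cdot G_0=1,\qquad H_0\cdot H'_0=4.$$
On $T$, twice the boundary minus $\operatorname{div}(x^2w)$ is a member of $|-2K_T|$. Following it through the blow-ups, we get
$$D=U+3V+\sum_{i=1}^4i(G_i+G'_i)+2(H_1+2H_2+H_3)+2(H'_1+2H'_2+H'_3)\in|-2K|.$$

Each of the functions $x$, $w$ and $x^2w$ defines a ruling of $X$. The ruling $f$ given by $w$ has the section $G_4$ and exactly three singular fibres:
$$\begin{aligned}
F_1&=U+4G_0+3G_1+2G_2+G_3,\\
F_2&=V+G'_1+2G'_2+3G'_3+4G'_4+4H'_1+8(H'_2+H'_3+H'_4),\\
F_3&=H_0+H_1+H_2+H_3+H_4.
\end{aligned}$$
The ruling given by $x^2w$ has the fibres
$$F_4=U+2G_0+G_1+2G'_0+G'_1,\qquad F_5=V+J+J',$$
where $J=G_3+2G_4+2H_1+4(H_2+H_3+H_4)$.

**6.3** The group $\operatorname{Pic}X$ is generated by $G_4$ and the components of $F_1,F_2,F_3$. Using $F_1\sim F_2\sim F_3$, we see that the 16 components of $D$, together with $H_4$ and $H'_4$, form a basis over $\mathbb Q$. Put
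$$\alpha=2H_0+H_1-H_3-2H_4.$$
The classes $\alpha,\alpha'$ are orthogonal to all components of $D$, and $\alpha\cdot H_4=1$, $\alpha\cdot H'_4=0$. Hence they form an integral basis of the orthogonal complement $D^\perp$ of these components. Their intersection numbers are
$$\alpha^2=\alpha'^2=-4,\qquad\alpha\cdot\alpha'=16.$$
So $D^\perp$ is hyperbolic, and $D$ is negative definite. Thus $D$ is the only member of $|-2K|$. It is not twice a divisor, so $X$ is a Coble surface. All squares in $D^\perp$ are divisible by 4, so there is no $(-2)$-curve outside $D$.

Reverse the chain $F_3$, and fix the other generators of $\operatorname{Pic}X$ listed above. This preserves their intersection numbers, so it defines an isometry $\tau$. It permutes the components of $D$, and fixes $K$ and $f$. By Lemma 1.2 it preserves effective classes. So the group $\langle\tau,\iota\rangle$ permutes the $(-1)$-curves and the blow-down structures.

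Put $\lambda(y)=(y\cdot\alpha,\ y\cdot\alpha')=(a,a')$. On these coordinates $\iota$ acts by transposition, and $\tau$ acts by
$$(a,a')\mapsto(-a,\ a'+8a).$$
The projection of $y$ to $D^\perp_{\mathbb Q}$ has square $Q/60$, where $Q=a^2+8aa'+a'^2$. Define vectors $\lambda_i$, for $i\in\mathbb Z$, by
$$\lambda_0=(1,0),\qquad\lambda_1=(0,1),\qquad\lambda_{i-1}+\lambda_{i+1}=8\lambda_i.$$
Then $\iota\lambda_i=\lambda_{1-i}$ and $\tau\lambda_i=\lambda_{2-i}$. For $|i-1|=0,1,2,3,\dots$, the first coordinate of $\lambda_i$ has the increasing absolute values $0,1,8,63,\dots$.

**6.4 Lemma.**

1. *The $(-1)$-curves of $X$ form two sequences $E_i,\Gamma_i$ $(i\in\mathbb Z)$, determined by $\lambda(E_i)=\lambda_i$ and $\lambda(\Gamma_i)=2\lambda_i$.*
2. *Up to $\langle\tau,\iota\rangle$, a set of disjoint $(-1)$-curves is of one of two kinds:*

   *(A) a subset of $\{H_4,H'_4,G_0,G'_0\}$;*

   *(B) a subset of $\{H_0,H_4,H'_4,G_0\}$ containing $H_0$ and $H_4$.*

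*Proof.* (1) A $(-1)$-curve $R$ is not in $D$, and $R\cdot D=2$. From $F_1\sim F_2$ we get
$$R\cdot(U+3G_1+2G_2)\equiv R\cdot(G'_1+2G'_2)\pmod4.$$
It follows that $R$ has the same intersection numbers with the components of $D$ as one of the six curves
$$R_0=H_4,\ H'_4,\ H_0,\ H'_0,\ G'_0,\ G_0.$$
Their vectors are
$$\lambda(R_0)=(1,0),\ (0,1),\ (-1,8),\ (8,-1),\ (2,0),\ (0,2).$$
These are distinct modulo 4, while $\lambda(D^\perp)\subset4\mathbb Z^2$. Hence $\lambda(R)$ determines $R_0$, and therefore $R$. Moreover, $R$ and $R_0$ have the same value of $Q$, which is 1 or 4.

Suppose that $aa'<0$ and, say, $|a|\le|a'|$. Then $Q>0$ forces $|a'|>4|a|$, so $\tau$ decreases $|a|+|a'|$. We may therefore assume that $aa'\ge0$. After applying $\iota$ if necessary, $\lambda(R)=\pm\lambda(R_1)$ with $R_1=H_4$ or $G'_0$.

With the minus sign, $R+R_1$ would be a rational combination of the components of $D$ which is non-negative on all of them. Its coefficients would be non-positive, which is absurd. So $R=R_1$. The orbits of $H_4$ and $G'_0$ are the two sequences.

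(2) We have $E_0=H_4$, $E_1=H'_4$, $E_2=H_0$, $\Gamma_0=G'_0$ and $\Gamma_1=G_0$. For a $(-1)$-curve $R\ne H_0,H_4$, the expression for $F_3$ gives $|R\cdot\alpha|\le2R\cdot f$.

If $E_i$ is disjoint from $\Gamma_1$, then $E_i\cdot F_1=0$. If $\Gamma_i$ is disjoint from $\Gamma_1$, then $\Gamma_i\cdot F_1\le4$. In both cases $|i-1|\le1$. If $E_i$ is disjoint from $E_1$, then $E_i\cdot F_2\le8$, so $|i-1|\le2$. The group contains all translations of the indices, and (2) follows. ∎

**6.5** It remains to prove that $X$ is of rational type. Each divisor in the following table is integral and linearly equivalent to $-K$.

| Divisor | Components with negative coefficient |
|---|---|
| $\frac12(D-F_1+F_2)$ | $G_0,G_1$ |
| $\frac12(D-F_4+F_5)$ | $G_0,G'_0$ |
| $\frac12(D+F_1-F_2)$ | $H'_1,H'_2,H'_3,H'_4$ |
| $\frac12(D+F_4-F_5)$ | $H_3,H_4,H'_3,H'_4$ |
| $\frac12(D+F_1+F_2)-F_3$ | $H_0,H_4$ |

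Call these five sets, and their images under $\iota$, *forbidden*. Contracting all the curves of a forbidden set makes the anticanonical class effective. So a birational morphism from $X$ onto a Coble surface contracts no forbidden set.

**6.6** Suppose that there are morphisms $X\to X_1\to Y$ as in 5.1, with $X_1$ of elliptic type. Let $\Sigma$ be the set of curves contracted by $X\to Y$, and let $\mathcal E=K-K_Y$ be the exceptional canonical divisor. Removing the fixed part from $D+2\mathcal E$, we obtain a nef divisor $M$ with
$$0\le M\le D+2\mathcal E,\qquad|K+M|\ne\emptyset.$$
In particular, $M$ has degree at least 2 on every ruling.

Every forbidden subset of $\Sigma$ contains the curve contracted by $X_1\to Y$. Hence *$\Sigma$ does not contain two disjoint forbidden sets*.

All these properties are preserved by $\langle\tau,\iota\rangle$. So we may assume that the $(-1)$-curves of $X$ in $\Sigma$ form a set of kind (A) or (B). In case (B), the last contracted curve is $H_0$ or $H_4$. After applying $\tau$ if necessary, it is $H_0$.

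The other members of $\Sigma$ are components of $D$. Consider the four chains
$$(G_0,G_1),\qquad(G'_0,G'_1),\qquad(H_4,H_3,H_2,H_1),\qquad(H'_4,H'_3,H'_2,H'_1).$$
Suppose we contract initial segments of these chains which contain no forbidden set. Then the only components of $D$ that become $(-1)$-curves are next members of the chains. By induction, $\Sigma\setminus\{H_0\}$ is a union of initial segments of the four chains. Denote their lengths by $r,r',s,s'$.

Write $u,v,g_i,h_i,g'_i,h'_i$ for the coefficients of $M$. The inequality $M\le D+2\mathcal E$ gives
$$u\le1,\qquad g_0\le2r,\qquad g_2\le2,\qquad g_4\le4,$$
$$g_1\le1\ \text{ if }r\le1,\qquad h_3\le2\ \text{ if }s\le1,\qquad h_1\le2\ \text{ if }s\le3.$$
Intersecting $M$ with $U,V,G_2,G_3,G_4,H_1,H_2$ and $H_3+H_4$, we get
$$4u\le g_0+g'_0,\qquad4v\le g_4+g'_4,\qquad2g_2\le g_1+g_3,\qquad2g_3\le g_2+g_4,$$
$$3g_4\le g_3+v+h_2,\qquad2h_1\le h_0+h_2,\qquad2h_2\le h_1+h_3+g_4,\qquad h_3\le h_2.$$
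The same inequalities hold with primes. We always have $h'_0=0$, and in case (A) also $h_0=0$.

If $s\le3$, then $h_2\le2+g_4$ and $g_3\le1+\frac12g_4$, so $g_4\le2+\frac23v$. At least one of $s,s'$ is at most 3, and $4v\le g_4+g'_4\le8$. This excludes $v=2$. We conclude that
$$v\le1,\qquad\text{and}\qquad g_4\ge3\ \Longrightarrow\ s=4.\tag{6.1}$$
If $g_4=2$, then $g_3\le2$, so $h_2\ge3$. If moreover $h_0=0$, then $h_3\ge\frac32h_2-2>2$. Together with (6.1), this gives
$$g_4\ge2\ \text{ and }\ h_0=0\ \Longrightarrow\ s\ge2.\tag{6.2}$$
Both implications also hold with primes.

*Case (A).* The degree of $M$ on the ruling given by $x$ is $u+v\ge2$. So $u=v=1$. Then $g_0+g'_0\ge4$, which gives $r+r'\ge2$. Thus $\Sigma$ contains a forbidden set made of curves $G_i,G'_i$.

We also have $g_4+g'_4\ge4$. By (6.1) and (6.2), either one of $s,s'$ equals 4, or both are at least 2. So $\Sigma$ also contains a forbidden set made of curves $H_i,H'_i$. The two sets are disjoint, a contradiction.

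*Case (B).* Here $\Sigma\setminus\{H_0\}$ contains no forbidden set, so $r\le1$ and $s\le3$. Also $r'=0$, so $M\cdot f=g_4$. By (6.1), $g_4=2$.

If $g_3=2$, then $g_2=2$ and $g_1\ge2$, contrary to $r\le1$. So $g_3\le1$. Since $h_2\le4$, the inequality $6\le g_3+v+h_2$ forces $v=1$ and $h_2=4$. Then $h_3\ge4$, so $s\ge2$. Finally $g'_4\ge4v-g_4=2$, so $s'\ge2$ by (6.2). Thus $X\to X_1$ contracts the forbidden set $\{H_3,H_4,H'_3,H'_4\}$, a contradiction.

Hence $X$ is of rational type. Together with Lemma 6.4(1), this proves Theorem 6.1. ∎

**6.7 Remark.** The isometry $\tau\iota$ has the eigenvalue $4+\sqrt{15}$ on $D^\perp$. By Theorem 4.3(3), a power of it is induced by an automorphism. So a Coble surface of rational type can have an automorphism of positive entropy.
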